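# Symplectic foliations from persistent laminations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every finitely presented group, including the trivial group, is the fundamental group of a closed manifold with a strong symplectic foliation, in each odd dimension greater than three. So Novikov's theorem on the fundamental group has no symplectic counterpart. We also determine which simply connected 5-manifolds carry such a foliation after stabilization. The construction starts from a lamination glued to itself in the manner of Brittenham's persistent laminations, which survives a family of surgeries killing the fundamental group.

## §0. Introduction

Taut foliations are useful in dimension three largely because of what they forbid. By Novikov's theorem [No], a closed 3-manifold carrying one has infinite fundamental group. In higher dimensions tautness forbids very little. Meigniez [Me] showed that every closed manifold of dimension at least four with Euler characteristic zero has a codimension-one foliation with all leaves dense.

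There is another way to generalize. A foliation of an oriented 3-manifold is taut exactly when some closed 2-form is positive on its leaves [Su]. A codimension-one foliation of $M^{2n+1}$ is called *strong symplectic*, or *2-calibrated*, if some 2-form $\omega$, closed on $M$, restricts to a symplectic form on every leaf. (All of our foliations are $C^\infty$ and transversely oriented.)

These foliations have some of the rigidity seen in dimension three. Martínez Torres [Ma] showed that their leaf spaces are those of taut foliations of 3-manifolds. Gironella, Niederkrüger and Toussaint [GNT] found a Lagrangian version of the vanishing cycle which obstructs them. On the other hand, Venugopalan [Ve] used a foliated Lefschetz fibration to show that Novikov's theorem on leaves and closed transversals does not carry over to dimension five.

This leaves the most basic question: *can a closed simply connected manifold carry a strong symplectic foliation?* As far as we know, no example with finite fundamental group has been found. Examples do exist if $\omega$ need only be closed along the leaves. Mitsumatsu [Mi] built one on $S^5$, and Ibort and Martínez Torres [IM] built them with arbitrary fundamental group.

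In this paper we show that the answer is yes.

**Theorem 1.** *For every finitely presented group $G$ and every $n\geq2$, some closed $(2n+1)$-manifold with fundamental group $G$ carries a strong symplectic foliation with all leaves dense.*

Let $\widetilde S$ denote the non-trivial $S^3$-bundle over $S^2$.

**Theorem 2.** *Let $N$ be a closed simply connected 5-manifold such that $w_2(N)$ has an integral lift. For all sufficiently large $k$, the manifold $N\,\#\,k\widetilde S$ carries a strong symplectic foliation with all leaves dense.*

The hypothesis on $w_2$ is necessary, since the first Chern class of the tangent bundle to the leaves provides a lift.

The plan of the proof comes from Brittenham's persistent laminations [Br]. The tool for killing loops is Gompf's symplectic sum [Go], whose foliated versions appear in [IM] and [Ma]. The idea of killing a loop in some leaves while it survives in others is already present in [Ve], and suspensions with invariant Cantor sets go back to Sacksteder [Sa].

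## §1. The motivating example

A compact leaf of a strong symplectic foliation has positive symplectic volume, so it represents a non-zero homology class. A simply connected example therefore has no compact leaves, and must be held together by something else.

Brittenham [Br], generalizing an example of Oertel, adds a tube to a Seifert surface and glues its boundary back into its interior. The resulting branched surface has one sector and the branch equation $x=x+x$. No positive number solves this equation, so no compact surface is carried. A Cantor set does solve it, and produces a lamination. He then threads a knot through two compressing disks, and shows that the lamination remains essential under every non-trivial surgery.

We are interested in the one surgery that he has to exclude. The boundaries of the two disks are meridians of the knot. So the knot group is normally generated by loops in the boundary leaves of the lamination. The trivial filling kills these loops from the complementary side, without touching the lamination, and the whole group dies with them. In dimension three this destroys tautness. We shall see that in dimension five the analogous filling can be made without losing the closed 2-form.

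It is convenient to use the equation $x=x+x+x$ instead. Let $C\subset[0,1]$ consist of the numbers having a base 5 expansion with digits $0,2,4$, and put $\mathcal C=C+2\mathbb Z$. Then $5C=\mathcal C\cap[0,5]$.

Let $t(z)=z+8$, and let $\mathcal D$ be the group of increasing diffeomorphisms of $\mathbb R$ commuting with $t$. Let $K_1,K_2,K_3$ be the middle thirds of $[3,4]$, $[7,8]$, $[1,2]$, respectively. These lie in gaps of $\mathcal C$. Choose $h\in\mathcal D$ with

$$h(z)=\begin{cases}5z& z\in[0,1],\\ z+4& z\in K_3,\\ 6+(z-2)/5& z\in[2,7],\\ z& z\in K_2,\end{cases}$$

and set $h'(z)=h(z-4)+4$. Both maps preserve $\mathcal C$, and

$$h'=\mathrm{id}\ \text{ on }K_1,\qquad h=\mathrm{id}\ \text{ on }K_2,\qquad h'h=t\ \text{ on }K_3 .$$

So $h'$, $h$ and $t^{-1}h'h$ each fix an interval in a gap, and together they generate a group containing $t$. These three elements will play the part of the meridians.

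We need a little motion inside the gaps as well. In the interior of $K_i$ choose open intervals $J_i^0<J_i^1<J_i^2$ with disjoint closures. Choose $g_i^j\in\mathcal D$ moving each point of $J_i^j+8\mathbb Z$ to the right and fixing all other points. Put $g_i=g_i^1g_i^2$, and

$$h_1=h'g_1,\qquad h_2=hg_2g_3,\qquad h_3=h_1h_2 .$$

With $n_1=n_2=0$ and $n_3=1$, we have

$$h_i=t^{n_i}g_i\quad\text{on }K_i. \tag{$*$}$$

In particular $h_i$ preserves $K_i+8\mathbb Z$ and commutes with $g_i^0,g_i^1,g_i^2$. All of these maps preserve $\mathcal C$.

## §2. The constructions

We use two standard facts. First, a symplectic torus with trivial normal bundle in a symplectic 4-manifold has a neighborhood $D\times T^2$ with a product form, where $D$ is a disk [MS].

Second, suppose $T^2$ has area one. Then there is a compact simply connected symplectic 4-manifold $E$ which, near its boundary, is symplectomorphic to a collar of $\partial D\times T^2$ in $D\times T^2$ [Go]. Topologically, $E$ is the exterior of a regular fiber in the rational elliptic surface. Replacing $D\times T^2$ by $E$ is Gompf's sum. By van Kampen's theorem, its effect on the fundamental group is to kill the image of $\pi_1(T^2)$.

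Let $G=\langle y_1,\dots,y_m\mid r_1,\dots,r_l\rangle$. Let $F$ be the free group on $u_1,u_2$, and put $u_3=u_1u_2$. Take a closed oriented surface $\Sigma$ of genus $m+2$, with standard generators $\alpha_j,\beta_j$, and rename the $\alpha_j$ as $y_1,\dots,y_m,u_1,u_2$. Give $\Sigma\times T^2$ the form $\omega_\Sigma+db\wedge da$, where $b,a\in\mathbb R/\mathbb Z$.

Any smooth loop $\gamma:\mathbb R/\mathbb Z\to\Sigma$ determines a torus

$$T_\gamma=\{(\gamma(b),b,a)\}.$$

It is embedded and symplectic, with area one and trivial normal bundle. Any finite collection of such tori can be made disjoint by perturbing the loops.

Choose disjoint tori for a constant loop, for the $\beta_j$, for the relators, and for $u_1,u_2,u_3$. Perform Gompf's sum along all but the last three. This gives a closed symplectic manifold $X_0$ with

$$\pi_1(X_0)=G*F .$$

The remaining tori have disjoint neighborhoods $D_i\times T^2$, in which the $b$-circle represents $u_i$ and the $a$-circle is null-homotopic in $X_0$.

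Now add a handle to the interior of each $D_i$. This gives a once-punctured torus $U_i$, to which we extend the area form from a collar of $\partial D_i$. Replace $D_i\times T^2$ by $U_i\times T^2$, and call the resulting symplectic manifold $(X,\omega)$. Let $e_i,f_i$ be simple closed curves in $U_i$ meeting once.

Let $X^\circ$ be the part common to $X$ and $X_0$. Join the basepoint to its boundary components by arcs, chosen so that the $b$-circles represent exactly $u_1,u_2,u_3$ in $\pi_1(X_0)$. We write $u_i,a_i$ for the based $b$- and $a$-circles. Then $\pi_1(X)$ is obtained from $\pi_1(X^\circ)$ by adding the generators $e_i,f_i$, subject to the relations that they commute with $u_i,a_i$ and that $[e_i,f_i]=\partial D_i$. In particular, killing all of the $e_i$ and $f_i$ gives back $\pi_1(X_0)$.

Define $\rho:\pi_1(X)\to\mathcal D$ as follows. On $\pi_1(X^\circ)$ use the composition

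$$\pi_1(X^\circ)\to G*F\to F\to\mathcal D,$$

where the last map sends $u_i$ to $h_i$. This sends $a_i$ and $\partial D_i$ to the identity. On the new generators put

$$\rho(e_i)=g_i^0g_i^1,\qquad \rho(f_i)=g_i^1g_i^2 .$$

These commute with each other and with $h_i$, so all of the relations hold.

The group $\Gamma=\pi_1(X)\times\langle t\rangle$ acts freely and properly on $\widetilde X\times\mathbb R$. Here $\pi_1(X)$ acts by deck transformations on the first factor and by $\rho$ on the second, while $t$ acts on the second factor alone. The quotient $M_0$ is a circle bundle over $X$ with fundamental group $\Gamma$.

The sets $\widetilde X\times\{z\}$ descend to a foliation of $M_0$ whose leaves are covers of $X$. The pullback of $\omega$, which we also call $\omega$, makes it strong symplectic.

The set $\widetilde X\times\mathcal C$ descends to a lamination $\mathcal L$. It has no compact leaves. Indeed, a finite orbit on $\mathbb R/8\mathbb Z$ would make translation number additive on the image of $\rho$. But $h_1$ and $h_2$ have fixed points, while $h_1h_2$ moves a point by exactly $8$.

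## §3. Persistence

We now describe the surgery which takes the place of the trivial filling. It needs a loop acting on an interval without fixed points, so that the leaves spiral and a closed transversal appears. This is why we added the handles.

Suppose that $X$ contains $Y\times(-\epsilon,\epsilon)$, where $Y=(\mathbb R/\mathbb Z)^3$, with coordinates $(c,b,a,s)$ in which

$$\omega=ds\wedge dc+db\wedge da .$$

Let $\gamma_c,\gamma_b,\gamma_a\in\Gamma$ be lifts of the three coordinate loops, based using a common arc. Suppose that they preserve an open interval $J$ of length less than $8$, and act on it as

$$g,\qquad g^\kappa,\qquad \mathrm{id},$$

respectively, where $\kappa\in\{0,1\}$ and $g(z)>z$ throughout $J$. Let $V\subset M_0$ be the open sub-bundle over $Y\times(-\epsilon,\epsilon)$ with fiber $J$.

**Proposition.** *There is a surgery, supported in a compact subset of $V$, which produces another strong symplectic foliation. Its effect on the fundamental group is to kill $\gamma_b\gamma_c^{-\kappa}$ and $\gamma_a$.*

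There are three things to do.

(1) *Straighten the foliation.*

Since $J/\langle g\rangle$ is a circle, there is a diffeomorphism $\tau:J\to\mathbb R$ with $\tau(gz)=\tau(z)+1$. So $V$ is the quotient of the space with coordinates $(c,b,a,s,\tau)$ by the action of $(p,q,r)\in\mathbb Z^3$ given by

$$(c,b,a,s,\tau)\mapsto(c+p,\ b+q,\ a+r,\ s,\ \tau+p+\kappa q).$$

Put $w=\tau-c-\kappa b$ and $a'=a+\kappa s$. The functions $w$ and $s$ are invariant, and the group acts on $(\tau,b,a')$ by all integer translations. Therefore

$$V=S^1_\tau\times\{(w,s):|s|<\epsilon\}\times T^2_{(b,a')},$$

and the leaves in $V$ are the level sets of $\tau$. The two circles of the last factor correspond to $(p,q,r)=(-\kappa,1,0)$ and $(0,0,1)$. They represent $\gamma_b\gamma_c^{-\kappa}$ and $\gamma_a$.

(2) *Straighten the form.*

Substituting $c=\tau-w-\kappa b$ gives

$$\omega=dw\wedge ds+db\wedge da'+ds\wedge d\tau .$$

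Let $\chi(w,s)$ be a compactly supported function equal to $1$ near a small round disk $D$ centered at the origin. Replace $\omega$ by

$$\omega-d(\chi s)\wedge d\tau .$$

This form is closed. It agrees with $\omega$ outside a compact subset of $V$, and it has the same restriction to every leaf. Near $S^1\times D\times T^2$ it is the product form $dw\wedge ds+db\wedge da'$.

(3) *Cut and paste.*

Replace $S^1\times D\times T^2$ by $S^1\times E$, foliated by the copies of $E$ and carrying the form pulled back from $E$. The foliations and the closed forms agree near the boundary. So the new foliation is strong symplectic.

The map $\pi_1(S^1\times\partial E)\to\pi_1(S^1\times E)=\mathbb Z$ is onto, and its kernel is generated by $\partial D$ and $\pi_1(T^2)$. The original piece $S^1\times D\times T^2$ had the same description, with kernel generated by $\partial D$ alone. By van Kampen's theorem, the new fundamental group is the old one modulo the normal closure of $\pi_1(T^2)$. ∎

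We apply this three times for each $i$. The curves $e_i$ and $f_i$ have annular neighborhoods in $U_i$ with area form $ds\wedge dc$. So we may take $Y=e_i\times T^2$ or $Y=f_i\times T^2$. Put $\hat u_i=u_it^{-n_i}$, and take $\gamma_b=\hat u_i$ and $\gamma_a=a_i$. By $(*)$, the element $\hat u_i$ acts on $K_i$ as $g_i^1g_i^2$. The hypotheses therefore hold in each of the following cases.

| $\gamma_c$ | $J$ | $\kappa$ | elements killed |
|---|---|---|---|
| $e_i$ | $J_i^0$ | $0$ | $\hat u_i,\ a_i$ |
| $e_i$ | $J_i^1$ | $1$ | $\hat u_ie_i^{-1},\ a_i$ |
| $f_i$ | $J_i^2$ | $1$ | $\hat u_if_i^{-1},\ a_i$ |

The holonomy over $U_i\times T^2$ preserves each $J_i^j$ modulo $8$. So the three open sets $V$ belonging to a given $i$ are disjoint. Those belonging to different $i$ lie over disjoint parts of $X$. We can therefore perform all nine surgeries at once, obtaining a closed 5-manifold $M$ with a strong symplectic foliation. Every surgery takes place in the complement of $\mathcal L$, which persists in $M$.

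In $\pi_1(M)$ we have killed all of the $\hat u_i$, and hence all of the $e_i$ and $f_i$. The $a_i$ were already trivial in $\pi_1(X_0)$. So

$$\pi_1(M)=\big((G*F)\times\langle t\rangle\big)\big/\langle\!\langle\,u_1,\ u_2,\ u_1u_2t^{-1}\,\rangle\!\rangle\ \cong\ G .$$

When $G$ is trivial, this is the simply connected example we were looking for.

## §4. Making every leaf dense

Having used the lamination to kill $t$, we can afford to add holonomy which does not preserve it.

Choose an irrational $\eta\in(0,1)$, and put $K_4=[0,1]$ and $K_5=[3,4]$. Choose $\bar h_4\in\mathcal D$ equal to the identity on $K_4$ and to $z\mapsto z+\eta$ on $K_5$. Put $\bar h_5(z)=\bar h_4^{-1}(z+\eta)$. Then $\bar h_5$ is the identity on $K_5$, and $\bar h_4\bar h_5$ is translation by $\eta$.

For $i=4,5$, choose $J_i^j$ and $g_i^j$ in $K_i$ as before, and set $h_i=\bar h_ig_i$ and $n_i=0$. Then $(*)$ holds for these indices too.

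Add $u_4,u_5$ to the free basis of $F$, raise the genus of $\Sigma$ by two, and repeat §§2–3 with $i=1,\dots,5$. The definition of $\rho$ and the surgeries used only $(*)$, one index at a time. The new surgeries kill the new generators, so again $\pi_1(M)\cong G$.

The image of $\rho$ now contains $\bar h_i=\rho(u_if_i^{-1})$ for $i=4,5$, and so it contains an irrational rotation. Every leaf of $M_0$ is therefore dense.

A leaf meets each surgery region in a union of slices $\{\tau\}\times D\times T^2$. Removing these does not disconnect it, and each is replaced by the connected manifold $\{\tau\}\times E$. So the leaves of $M$ correspond to those of $M_0$. Each is dense outside the surgery regions, and contains a dense set of slices inside them. Hence every leaf of $M$ is dense.

This proves Theorem 1 for $n=2$. For larger $n$, take the product with $\mathbb{CP}^{n-2}$. ∎

## §5. Some examples

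We now take $G$ trivial in §4, and determine which manifolds can be obtained.

We use Barden's classification [Ba] in the following form. Suppose that a closed simply connected 5-manifold has an integral lift of $w_2$. Then the torsion subgroup of its second homology has the form $A\oplus A$. If also $w_2\neq0$, then the manifold is determined up to diffeomorphism by its second homology.

There is some unused freedom in the Proposition. We may center $D$ at any point $(w_0,0)$, and so make any number of disjoint surgeries in the same $V$. We may also change the framing. Let $(R,\theta)$ be polar coordinates on $D$, and put $\theta'=\theta+2\pi\nu\tau$, where $\nu\in\mathbb Z$. Then

$$\omega=R\,dR\wedge d\theta'+db\wedge da'+d(s-\pi\nu R^2)\wedge d\tau .$$

The last term can be cut off exactly as in step (2). We can then cut and paste using the new product structure.

Given $A=\bigoplus\mathbb Z/\nu_j$, make one extra surgery for each summand, with framing $\nu_j$, in the set $V$ belonging to $J_1^0$. The original surgeries have framing zero. The result $M$ is still simply connected, and its leaves are still dense. We claim that the torsion subgroup of $H_2(M)$ is $A\oplus A$.

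Index all of the surgeries by $j$. The $j$th takes place along a 3-torus $Y_j$, which is a section of $M_0$ over some $e_i\times T^2$ or $f_i\times T^2$. We group the $Y_j$ into *families*, according to the 3-torus of $X$ over which they lie. Every family has a member with framing zero.

Let $M^\circ$ be the part common to $M_0$ and $M$. On its $j$th boundary component, let $\mu_j$ be the meridian $\partial D$, and let $c,b,a$ be the coordinate circles of $Y_j$, pushed off in the $s$ direction. The circle factor of $S^1\times E$ represents $\tau_j=c-\nu_j\mu_j$. Write $\Lambda\cong\mathbb Z^2$ for the group generated by $b$ and $a$.

(1) *The torsion of $H_2(M)$ is that of $H_2(M^\circ)/S$, where $S$ is generated by the classes $c\times\mu_j$ and $\tau_j\times\gamma$, for $\gamma\in\Lambda$.*

Since $E$ is simply connected, $H_1(E,\partial E)=H_3(E,\partial E)=0$. The group $H_2(E,\partial E)$ is free and maps onto $H_1(\partial E)$. By excision and the Künneth formula, $H_2(M,M^\circ)$ is free, and the image of $H_3(M,M^\circ)$ in $H_2(M^\circ)$ is generated by the groups $\tau_j\times H_1(\partial E)$. This image is $S$. (When $\kappa=1$ the torus factor contains $b-c$ in place of $b$. But then $\nu_j=0$, and $c\times(b-c)=c\times b$.) The exact sequence of the pair gives (1).

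(2) *The image of $S$ in $H_2(M_0)$ is freely generated by the classes $c\times b$ and $c\times a$, one pair for each family, and the quotient by this image is torsion-free.*

The presentation in §2 shows that $H_1(X)$ is free, so all of the homology of $X$ is free. The circle bundle $M_0$ is trivial, because it is covered by an $\mathbb R$-bundle over $X$. So $H_2(M_0)$ is free as well.

The classes in question project to $e_i\times b$, $e_i\times a$, $f_i\times b$ and $f_i\times a$ in $X$, and these have a unimodular intersection matrix. They therefore form a basis of a direct summand, both in $H_2(X)$ and in $H_2(M_0)$.

(3) *Computing the torsion.*

Let $Z$ be the kernel of $H_2(M^\circ)\to H_2(M_0)$. By (1) and (2), we need the torsion of $Z/(Z\cap S)$.

The exact sequence of $(M_0,M^\circ)$ identifies $Z$ with $\bigoplus H_1(Y_j)$, modulo the intersections of the $Y_j$ with classes in $H_3(M_0)$. Under this identification, $\gamma\in H_1(Y_j)$ corresponds to $\gamma\times\mu_j$. Dividing by the classes $c\times\mu_j$ leaves one copy $\Lambda_j$ of $\Lambda$ for each $j$.

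Members of a family are isotopic along the fibers, so a class in $H_3(M_0)$ meets all of them in the same element. The preimage of $f_i\times\gamma$ meets the family over $e_i$ in $\pm\gamma$, and can be pushed off every other family. The same holds with $e_i$ and $f_i$ exchanged. So the relations coming from $H_3(M_0)$ kill exactly the diagonal copy of $\Lambda$ in each family.

By (2), the rest of $Z\cap S$ is generated by the differences $\tau_j\times\gamma-\tau_{j'}\times\gamma$ within a family. The pushed-off tori $c\times\gamma$ for $j$ and $j'$ cobound a union of fiber arcs in $M^\circ$. This union misses the tori over $e_i$ because $s\neq0$ on it. It misses the torus over $f_i$ because $J_i^2$ does not lie between $J_i^0$ and $J_i^1$. So these differences give the relations

$$\nu_j\gamma_j=\nu_{j'}\gamma_{j'},$$

where $\gamma_j$ denotes $\gamma$ in $\Lambda_j$.

In each family, take $j'$ with $\nu_{j'}=0$, and use the diagonal relations to eliminate $\Lambda_{j'}$. What remains is the direct sum of the groups $\Lambda_j/\nu_j\Lambda_j$ over the other members. Its torsion subgroup is $A\oplus A$, as claimed.

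Finally, blow up $X$ at points away from the $U_i\times T^2$. Each blow-up replaces an $S^1\times B^4$ in $M$ by the product of $S^1$ with a blown-up ball. By the Mayer–Vietoris sequence, this adds one infinite cyclic summand to $H_2(M)$. The exceptional sphere lies in a leaf, and $w_2(M)$ is non-zero on it.

So, for every finite abelian group $A$ and every sufficiently large $d$, we obtain a simply connected example with $w_2\neq0$ and

$$H_2(M)\cong\mathbb Z^d\oplus A\oplus A .$$

Its class $w_2$ has an integral lift, as noted in §0. For $k\geq1$, the manifold $N\,\#\,k\widetilde S$ also has a non-zero $w_2$ with an integral lift, and its second homology is $H_2(N)\oplus\mathbb Z^k$. Theorem 2 now follows from Barden's classification. ∎

## §6. Concluding remarks

We do not know whether the stabilization in Theorem 2 is needed. In particular, our method says nothing about $S^5$. There the form $\omega$ would have to be exact, whereas every copy of $E$ contains closed symplectic surfaces. Mitsumatsu's foliation does not help, since it has a compact leaf.

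The singular fibers in $E$ also make $\omega$ non-zero on $\pi_2$ of the leaves. It remains possible that some form of Novikov's theorem holds when the leaves are symplectically aspherical, as they are for most taut foliations of 3-manifolds. Deciding this would require either a different way of killing loops in the complement of the lamination, or a reason why none exists.

## References

[Ba] D. Barden, *Simply connected five-manifolds*, Ann. of Math. 82 (1965), 365–385.

[Br] M. Brittenham, *Persistent laminations from Seifert surfaces*, arXiv:math/9807139.

[GNT] F. Gironella, K. Niederkrüger and L. Toussaint, *Vanishing cycles of symplectic foliations*, preprint (2022).

[Go] R. Gompf, *A new construction of symplectic manifolds*, Ann. of Math. 142 (1995), 527–595.

[IM] A. Ibort and D. Martínez Torres, *A new construction of Poisson manifolds*, J. Symplectic Geom. 2 (2003), 83–107.

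[Ma] D. Martínez Torres, *Codimension-one foliations calibrated by nondegenerate closed 2-forms*, Pacific J. Math. 261 (2013), 165–217.

[MS] D. McDuff and D. Salamon, *Introduction to Symplectic Topology*, Oxford University Press.

[Me] G. Meigniez, *Regularization and minimization of codimension-one Haefliger structures*, J. Differential Geom. 107 (2017), 157–202.

[Mi] Y. Mitsumatsu, *Leafwise symplectic structures on Lawson's foliation*, J. Symplectic Geom. 16 (2018), 817–838.

[No] S. P. Novikov, *Topology of foliations*, Trans. Moscow Math. Soc. 14 (1965).

[Sa] R. Sacksteder, *On the existence of exceptional leaves in foliations of co-dimension one*, Ann. Inst. Fourier 14 (1964), 221–225.

[Su] D. Sullivan, *Cycles for the dynamical study of foliated manifolds and complex manifolds*, Invent. Math. 36 (1976), 225–255.

[Ve] S. Venugopalan, *Novikov's theorem in higher dimensions?*, preprint (2019).
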